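# Near-Optimal Distributed Ruling Sets of Constant Radius in General Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a 3-ruling set of an arbitrary graph can be computed in $\widetilde O(\log\log n)$ randomized LOCAL rounds. Previously, $\log^{\Omega(1)}n$ rounds were the best known for every constant radius. We also show that a 2-ruling set can be computed deterministically in $\widetilde O(\log n)$ rounds, improving on $\widetilde O(\log^{5/3}n)$. Both results match known lower bounds up to lower-order factors.

## 1. Introduction

A *$\beta$-ruling set* of a graph is an independent set $I$ such that every vertex is within distance $\beta$ of $I$. A 1-ruling set is a maximal independent set (MIS). In the LOCAL model, MIS takes $O(\log n)$ randomized rounds [Lub86], and Khoury and Schild recently proved a lower bound of $\Omega(\log n/\log\log n)$ [KS26]. Kothapalli and Pemmaraju [KP12] asked whether $O(1)$-ruling sets can be computed much faster than an MIS.

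### Previous results

**Randomized algorithms.** For general graphs of maximum degree $\Delta$, the best bound was $O(\beta\log^{1/\beta}\Delta)+\mathrm{poly}(\log\log n)$ rounds [BKP14, Gha16, RG20]. For $\beta=3$ this is $O(\log^{1/3}n)$. Time $O(\log\log n)$ was known for $\beta=O(\log\log n)$ [GV07, SEW13].

Constant radius in $\mathrm{poly}(\log\log n)$ rounds was known only for restricted graphs. Besides low-degree graphs, these include trees and high-girth graphs [BMU25], graphs of low arboricity [KP12, BLMU26], and graphs of small local independence [FGHMN26, Lemma 2.1].

**Deterministic algorithms.** For every constant $\beta$, the best bound in terms of $n$ was the $\widetilde O(\log^{5/3}n)$-round MIS algorithm of Ghaffari and Grunau [GG24]. They obtained $\widetilde O(\log n)$ rounds for $\beta=O(\log\log n)$.

**Lower bounds.** For every constant $\beta$, randomized algorithms need $\Omega(\log\log n/\log\log\log n)$ rounds, and deterministic algorithms need $\Omega(\log n/\log\log n)$ rounds [BBKO22].

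### New results

**Theorem 1.** A randomized LOCAL algorithm computes a 3-ruling set of any $n$-vertex graph, with high probability, in $O(\log\log n\cdot(\log\log\log n)^5)$ rounds.

**Theorem 2.** A deterministic LOCAL algorithm computes a 2-ruling set of any graph with at most $n$ vertices in $O(\log n\cdot(\log\log n)^5)$ rounds. This holds even for identifiers as large as $2^n$.

These theorems determine the following complexities on general graphs, up to lower-order factors.

| Problem | Previous upper bound | Complexity |
|---|---|---|
| Randomized, constant $\beta\ge3$ | $O(\log^{1/\beta}n)$ | $\widetilde\Theta(\log\log n)$ |
| Deterministic, constant $\beta\ge2$ | $\widetilde O(\log^{5/3}n)$ | $\widetilde\Theta(\log n)$ |

We do not settle the randomized case $\beta=2$. Our algorithms use the unbounded messages and local computation of the LOCAL model, and we do not optimize constants.

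### The idea

We start from the *degree drop* of Baumecker, Latypov, Maus and Uitto [BLMU26]. They run one Luby step on the low-degree vertices and one on all vertices. A vertex is covered with high probability if the number of competitors near it greatly exceeds their degree. Low arboricity forces this to happen at every high-degree vertex, so the maximum degree falls polynomially in $O(1)$ rounds.

In a general graph, neighborhoods need not expand in this way. We turn this failure into progress. A vertex that survives both Luby steps has few competitors near it, and this lets us merge the survivors into clusters so that each sees few clusters. The quantity that falls polynomially is therefore the *number of adjacent clusters*. Linear programming duality converts a clustering back into weights on which Luby steps can be run.

Cluster degree and rounding inside clusters come from [GG23]. Our deterministic algorithm also uses local rounding [GK21, FGGKR23], and adapts the sampling and recursion schemes of [GG24]. We prove the versions we need.

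## 2. Preliminaries

All vertices know the bound $n$, which we may assume is sufficiently large. Except in Theorem 2, identifiers have $O(\log n)$ bits. Logarithms are binary.

Distances are always measured in the input graph $G=(V,E)$. Let $B_i(v)$ be the ball of radius $i$ around $v$, let $N[v]=B_1(v)$, and let $N[A]=\bigcup_{v\in A}N[v]$. For weights $z$, write $z(A)=\sum_{v\in A}z_v$.

A **$(k,\rho)$-clustering** of $W\subseteq V$ is a partition of $W$ into clusters such that:

- any two vertices in a cluster are at distance at most $\rho$;
- for each $v\in W$, the set $N[v]$ meets at most $k$ clusters.

We always take $\rho\ge1$. Singletons form an $(n,1)$-clustering. Restricting a clustering to a subset preserves both parameters. The vertex of smallest identifier in a cluster can perform any computation on the cluster's constant-radius neighborhood in $O(\rho)$ rounds.

We use two results from the distributed literature.

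**Fact A (weighted defective coloring; [KS18], [GK21, Lemma 6.1]).** Given $\varepsilon>0$ and a graph with nonnegative edge weights and identifiers at most $M$, one can deterministically compute in $O(\log^*M)$ rounds a coloring with $O(\varepsilon^{-2})$ colors whose monochromatic edges carry at most an $\varepsilon$ fraction of the total weight.

**Fact B (shattering; [Gha16], with the corrected analysis in [GHMN26]).** In a graph with at most $n$ vertices and maximum degree at most $\Delta\ge2$, one can compute in $O(\log\Delta)$ rounds an independent set $J$ such that, with high probability, every component left after deleting $N[J]$ has at most $\Delta^{O(1)}\log n$ vertices.

## 3. Reducing general graphs to polylogarithmic degree

**Theorem 3.** In $O(\log\log n)$ rounds one can compute, with high probability, an independent set $I$ and a set $S\subseteq V\setminus N[I]$ such that:

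1. $G[S]$ has maximum degree $O(\log^8n)$;
2. every vertex is within distance 3 of $I$ or belongs to $N[S]$.

### 3.1 A weighted Luby step

Call nonnegative weights $z$ **$D$-bounded** if $z(N[u])\le D$ whenever $z_u>0$. Let every vertex of positive weight draw an independent exponential clock of rate $z_u$. Let $M$ be the set of these vertices whose clock is smaller than all neighboring clocks. Then $M$ is independent.

The next lemma replaces the read-$k$ argument of [BLMU26] and needs no arboricity assumption.

**Lemma 4.** If $z$ is $D$-bounded, then $\Pr[M\cap A=\emptyset]\le2^{-z(A)/D}$ for every $A\subseteq V$.

*Proof.* Delete the vertices of weight zero and induct on $|A|$. The empty case is trivial.

Let $u$ have the smallest clock in $N[A]$. Each particular $u$ does so with probability $z_u/z(N[A])$. If $u\in A$, then $u\in M$.

Otherwise $A_u=A\setminus N[u]$ is smaller than $A$, and $N[A_u]\subseteq N[A]\setminus\{u\}$. The event $M\cap A_u=\emptyset$ depends only on the order of the clocks in $N[A_u]$. By memorylessness, conditioning on $u$ being first does not change the distribution of this order. Putting $d_u=z(A\cap N[u])$, induction gives
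$$
\Pr[M\cap A=\emptyset]\le\frac{2^{-z(A)/D}}{z(N[A])}\sum_{u\in N[A]\setminus A}z_u\,2^{d_u/D}.
$$
Since $0\le d_u\le D$, we have $2^{d_u/D}\le1+d_u/D$. Moreover,
$$
\sum_u z_ud_u\le\sum_{a\in A}z_a\,z(N[a])\le D\,z(A).
$$
The sum in the first display is therefore at most $z(N[A]\setminus A)+z(A)=z(N[A])$. ∎

We maintain an independent set $I$, initially empty. In this section, $U$ always denotes the *current* set of vertices at distance more than 3 from $I$. Let $\lambda=c\log n$ for a large constant $c$.

For $D$-bounded weights $z$ supported on $N[U]$, the operation $\mathrm{Cover}(z,D)$ adds $M$ to $I$. It takes $O(1)$ rounds. It preserves independence because $N[U]$ is disjoint from $N[I]$. By Lemma 4, with high probability, afterwards
$$
z(B_3(v))<\lambda D\qquad\text{for every }v\in U. \tag{1}
$$

In total, this section involves $O(n\log\log n)$ bad events. Each has probability at most $e^{-\lambda/3}$, conditioned on the preceding steps. We assume below that none occurs.

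### 3.2 From clusters to bounded weights

**Lemma 5.** Given a $(k,4)$-clustering of $U$, in $O(1)$ rounds we can enlarge $I$ and compute weights $x^C\ge0$ for every cluster $C$ such that, for the updated $U$:

1. $x^C(N[v])\ge1$ for every $v\in C\cap U$;
2. $x=\sum_Cx^C$ is supported on $N[U]$ and is $\lambda k$-bounded.

*Proof.* Each cluster $C$ computes optimal solutions of the following dual linear programs in nonnegative variables:
$$
\min\sum_{s\in N[C]}x^C_s\quad\text{subject to }x^C(N[u])\ge1\ \text{ for all }u\in C,
$$
$$
\max\sum_{u\in C}y^C_u\quad\text{subject to }y^C(N[s])\le1\ \text{ for all }s\in N[C].
$$
Extend both solutions by zero. By complementary slackness, $x^C_s>0$ implies $y^C(N[s])=1$, and $y^C_u>0$ implies $x^C(N[u])=1$. Hence, for every $A\subseteq V$,
$$
x^C(A)=\sum_{s\in A}x^C_s\,y^C(N[s])=\sum_{u\in N[A]}y^C_u\,x^C(A\cap N[u])\le y^C(N[A]). \tag{2}
$$

The weights $y=\sum_Cy^C$ are supported on $U$. They are $k$-bounded, because for $u\in U$ at most $k$ clusters contribute to $y(N[u])$, and each contributes at most 1. Run $\mathrm{Cover}(y,k)$. By (1) and (2), every remaining $v\in U$ satisfies
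$$
x(B_2(v))\le y(B_3(v))<\lambda k.
$$

Now set every $x^C$ to zero outside $N[U]$. This preserves property 1. Any $s$ still in the support has $N[s]\subseteq B_2(v)$ for some $v\in U$, which gives property 2. ∎

### 3.3 The cluster degree drop

**Lemma 6.** Given a $(k,4)$-clustering of $U$, in $O(1)$ rounds we can enlarge $I$ and compute a $(3\lambda^3\sqrt k,\,4)$-clustering of the updated $U$.

*Proof.* Apply Lemma 5 and then perform three steps.

1. Run $\mathrm{Cover}(x,\lambda k)$.
2. Call $v\in U$ *light* if $x(B_2(v))<\sqrt k$, and *heavy* otherwise. Let $L$ be the set of light vertices, and let $x'$ be the restriction of $x$ to $N[L]$. Each $s\in N[L]$ has $N[s]\subseteq B_2(v)$ for some light $v$, so $x'$ is $\sqrt k$-bounded. Run $\mathrm{Cover}(x',\sqrt k)$.
3. Make each $s\in V$ a *center* independently with probability $\min\{1,\lambda x_s/\sqrt k\}$. Each remaining heavy vertex chooses a center within distance 2. Vertices choosing the same center form a new cluster. The remaining light vertices keep their old clusters.

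A heavy vertex has no center within distance 2 with probability at most $e^{-\lambda}$. All resulting clusters have diameter at most 4.

Fix a remaining $v\in U$. By (1),
$$
x(B_3(v))<\lambda^2k\qquad\text{and}\qquad x'(B_3(v))<\lambda\sqrt k.
$$

Each new cluster meeting $N[v]$ has its center in $B_3(v)$. The expected number of centers there is at most $\lambda^3\sqrt k$. By a Chernoff bound, there are at most $2\lambda^3\sqrt k$, except with probability $e^{-\lambda/3}$.

If an old cluster $C$ still meets $N[v]$, it does so in a light vertex $w$. We have $x^C(N[w])\ge1$ and $N[w]\subseteq N[L]\cap B_2(v)$. Thus $x^C$ contributes at least 1 to $x'(B_3(v))$, and there are at most $\lambda\sqrt k$ such clusters. Adding the two counts proves the lemma. ∎

*Proof of Theorem 3.* Start with singletons and apply Lemma 6 repeatedly. By induction, after $i$ applications the cluster degree is at most $9\lambda^6n^{2^{-i}}$. After $\lceil\log\log n\rceil$ applications it is at most $k=18\lambda^6$.

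Apply Lemma 5 once more. Put each $s$ into $S$ independently with probability $\min\{1,\lambda x_s\}$. Then $S\subseteq N[U]\subseteq V\setminus N[I]$.

Every $v\in U$ has $x(N[v])\ge1$, so $v\in N[S]$ except with probability $e^{-\lambda}$. Since $x$ is $\lambda k$-bounded, Chernoff bounds show that all degrees in $G[S]$ are at most $2\lambda^2k=36\lambda^8$. ∎

## 4. Deterministic 2-ruling sets

We again grow an independent set $I$. In this section, a vertex is **covered** if it is within distance **2** of $I$. If $v$ is uncovered, then $N[v]\cap N[I]=\emptyset$.

We will reduce the cluster degree $k$ polynomially in roughly $\log k$ rounds, while giving up on a $k^{-\Omega(1)}$ fraction of the vertices. A recursion then balances time against this loss.

### 4.1 Rounding and sampling

We work with virtual *items* hosted at vertices. Their identifiers will be at most $2^{O(n)}$, so Fact A takes $O(\log^*n)$ virtual rounds.

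**Lemma 7.** Let
$$
F(\xi)=c_0+\sum_ac_a\xi_a+\sum_{\{a,b\}}c_{ab}\xi_a\xi_b
$$
be a multilinear polynomial with one Boolean variable per item. Suppose each host knows the terms involving its variables, and items sharing a term are hosted at distance $O(\rho)$. For $p,\varepsilon\in(0,1)$, in $O(\rho(\varepsilon^{-2}+\log^*n))$ rounds we can deterministically find $\xi$ with
$$
F(\xi)\le\mathbb E_pF+2\varepsilon\sum_{\{a,b\}}|c_{ab}|,
$$
where $\mathbb E_p$ refers to independent Bernoulli variables of mean $p$.

*Proof.* Apply Fact A with edge weights $|c_{ab}|$. Obtain $F'$ by deleting the monochromatic quadratic terms. Then $|F-F'|\le\varepsilon\sum|c_{ab}|$ at every Boolean point.

Fix the variables one color at a time. The conditional expectation of $F'$ is affine in the variables of the current color. Each of these variables can therefore take its minimizing value simultaneously. At the end, $F'(\xi)\le\mathbb E_pF'$, and the claim follows. ∎

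The following variant of the sampling method of [GG24] also controls specified pairs.

**Lemma 8.** There are constants $\eta\in(0,1)$ and $m_0$ for which the following holds. Let $m\ge m_0$. Suppose every vertex $v$ in a set $W$ of *clients* specifies item sets $A_v,T_v$ and a set $P_v$ of pairs of distinct items, all hosted within distance $O(\rho)$ of $v$. Suppose each $A_v$ is empty or has size at least $m$.

In $O(\rho\log m\log^*n)$ rounds we can deterministically find an item set $Y$ such that all but $m^{-\eta}|W|$ clients satisfy:

1. if $A_v\ne\emptyset$, then $A_v\cap Y\ne\emptyset$;
2. $|T_v\cap Y|\le m^{-0.99}|T_v|$;
3. at most $m^{-1.99}|P_v|$ pairs of $P_v$ are contained in $Y$.

*Proof.* Let $R=600^{200}$, and let $r$ be the largest integer with $4R^2(2R)^r\le m$. Every item $a$ has a level $\ell_a$, initially zero. We perform $2r$ steps. Each chooses a Boolean vector $\xi$ and increases every $\ell_a$ by $\xi_a$. The output is $Y=\{a:\ell_a\ge r\}$.

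A client with $A_v\ne\emptyset$ maintains a set $A'_v$, initially $A_v$. It is *running* until it has had $r$ successes. For a running client, a step is a *success* if at least $|A'_v|/(2R)$ items in $A'_v$ have $\xi_a=1$. In that case it retains exactly these items. Otherwise the step is a *failure*, and $A'_v$ is unchanged.

After $j\le r$ successes, all items in $A'_v$ have level at least $j$, and $|A'_v|\ge m/(2R)^j\ge4R^2$.

Let $f_v$ count the failures of $v$. With empty averages equal to zero, define
$$
\varphi_v=R^{f_v}+\operatorname*{avg}_{a\in T_v}R^{\ell_a}+\operatorname*{avg}_{\{a,b\}\in P_v}R^{\ell_a+\ell_b},
\qquad \Phi=\sum_{v\in W}\varphi_v.
$$

*Choosing one step.* A step multiplies $R^{\ell_a}$ by $1+(R-1)\xi_a$. For a running client, it multiplies $R^{f_v}$ by at most
$$
1+4R\Bigl(1-\frac R{|A'_v|}\sum_{a\in A'_v}\xi_a\Bigr)^2,
$$
since the square exceeds $1/4$ upon failure. For other clients $f_v$ is unchanged. Substituting these factors and using $\xi_a^2=\xi_a$ gives a multilinear quadratic upper bound $F(\xi)$ on the new potential.

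For $p=1/R$, the first factor has expectation at most 2. The second has expectation at most $1+4R^2/|A'_v|\le2$. Thus $\mathbb E_pF\le4\Phi$. The quadratic coefficients of $F$ are nonnegative and sum to at most $4R^3\Phi$. Lemma 7 with $\varepsilon=1/(8R^3)$ therefore finds, in $O(\rho\log^*n)$ rounds, a step whose new potential is at most $5\Phi$.

*The outcome.* At the end, $\Phi\le3\cdot25^r|W|$. Hence all but $2^{-r}|W|$ clients satisfy $\varphi_v\le3\cdot50^r\le150^r$.

Such a client has $f_v<r$. If $A_v\ne\emptyset$, it has therefore had $r$ successes, which proves property 1.

Maximality of $r$ gives $R^{-r}\le8R^32^r/m$. The fractions of $T_v$ and $P_v$ contained in $Y$ are consequently at most
$$
\frac{150^r}{R^r}\le\frac{8R^3\,300^r}{m}
\qquad\text{and}\qquad
\frac{150^r}{R^{2r}}\le\frac{64R^6\,600^r}{m^2},
$$
respectively. We have $600^r=R^{r/200}\le m^{0.005}$. Choose $m_0$ so that $64R^6\le m_0^{0.005}$. This proves properties 2 and 3. It also ensures $r\ge\log m/(2\log(2R))$, so we may take $\eta=1/(2\log(2R))$. ∎

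### 4.2 The deterministic cluster degree drop

Let $k_0$ be a sufficiently large constant.

**Lemma 9.** Let $\max\{k_0,\log n\}\le k\le n$, and let $W$ be a set of uncovered vertices with a $(k,\rho)$-clustering. In $O(\rho\log k\log^*n)$ rounds we can deterministically enlarge $I$ and find $W'\subseteq W$ such that:

- $W'$ is uncovered and has a $(k^{0.7},\rho+2)$-clustering;
- at most $k^{-\eta}|W|$ vertices of $W\setminus W'$ are uncovered.

*Proof.* Put $\tau=\lceil2\log k\rceil$ and $q=\lceil k^5\rceil$.

**Step 1: classify the vertices.** Set $W_1=W$. For $t=1,\dots,\tau$, each cluster $C$ considers the random greedy process on $C\cap W_t$, also known as Pivot [ACN08]. The process repeatedly picks a uniformly random remaining vertex $s$, puts it into an independent set $J_{C,t}$, assigns $\pi_t(v)=s$ to every remaining $v\in N[s]$, and deletes these vertices. The cluster computes the distribution of this process exactly, without using random bits.

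Define
$$
h_t(v)=\sum_{t'\le t}\sum_C\Pr[J_{C,t'}\cap N[v]\ne\emptyset],
$$
and set
$$
\begin{aligned}
H_t&=\{v\in W_t:h_t(v)\ge\sqrt k\},\\
L_t&=\{v\in W_t\setminus H_t:\Pr[\pi_t(v)\notin H_t]\ge1/2\},\\
W_{t+1}&=W_t\setminus(H_t\cup L_t).
\end{aligned}
$$
Vertices in some $H_t$ are *heavy*, and vertices in some $L_t$ are *light*.

While two adjacent vertices of a cluster both remain, they are equally likely to be picked next. Hence $\Pr[\pi_t(v)=s]=\Pr[\pi_t(s)=v]$, and so $\sum_v\Pr[\pi_t(v)=s]=1$ for every $s\in W_t$. It follows that
$$
\tfrac12|W_{t+1}|\le\sum_{v\in W_t}\Pr[\pi_t(v)\in H_t]=|H_t|\le|W_t|-|W_{t+1}|.
$$
Thus $|W_{\tau+1}|\le(2/3)^\tau|W|\le|W|/k$. We *discard* $W_{\tau+1}$, meaning that we exclude it from $W'$.

**Step 2: discretize the distributions.** For every $t$, each cluster $C$ chooses a list of $q$ possible outcomes $J$ of $J_{C,t}$. It requires that, for every vertex $v$, the frequencies of the two events
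$$
J\cap N[v]\ne\emptyset
\qquad\text{and}\qquad
(J\setminus H_t)\cap N[v]\ne\emptyset
$$
differ from their probabilities by at most $k^{-2}$. By Hoeffding's inequality, a random list fails with probability at most $4ne^{-2k}<1$. The cluster can therefore find a valid list by exhaustive search.

Each list entry is an item $a$, hosted in $C$, with time $t(a)=t$ and independent set $J_a$. Let $J_a^-=J_a\setminus H_{t(a)}$. For $s\in J_a$, define the set of *blockers*
$$
Z(a,s)=\{b\ne a:\ t(b)\le t(a),\ J_b\cap N[s]\ne\emptyset\}.
$$

For $v\in W$, at most $k\tau$ lists can meet $N[v]$. Their frequency errors sum to at most $\tau/k\le1$. Consequently:

- **(a)** Always $|Z(a,s)|\le\tau kq$. If $s\in J_a^-$, then $|Z(a,s)|\le2q\sqrt k$.
- **(b)** If $v$ is heavy, at least $q\sqrt k/2$ items have $J_a\cap N[v]\ne\emptyset$.
- **(c)** If $v\in C$ is light, at least $q/4$ items of $C$ have $J_a^-\cap N[v]\ne\emptyset$.

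**Step 3: perform two covering steps.** We use the following subroutine. Its input consists of sets $K_a\subseteq J_a\setminus N[I]$, a bound $D$ on $|Z(a,s)|$ for all $s\in K_a$, and an integer $m\ge m_0$ with $D<m^{0.99}$.

The clients are the vertices $v\in W$ for which at least $m$ items have $K_a\cap B_2(v)\ne\emptyset$. Each client takes exactly $m$ such items as $A_v$ and chooses $s_{v,a}\in K_a\cap B_2(v)$ for each. It sets $T_v=\emptyset$ and
$$
P_v=\bigl\{\{a,b\}:a\in A_v,\ b\in Z(a,s_{v,a})\bigr\}.
$$
Apply Lemma 8. For each $a\in Y$, add to $I$ all $s\in K_a$ with $Z(a,s)\cap Y=\emptyset$.

This preserves independence. Indeed, adjacent added vertices $s\in K_a$ and $s'\in K_b$ would have $a\ne b$. If, say, $t(b)\le t(a)$, then $b\in Z(a,s)\cap Y$, a contradiction.

Since $|P_v|\le mD<m^{1.99}$, a client satisfying Lemma 8 has some $a\in A_v\cap Y$ and no pair of $P_v$ inside $Y$. Then $s_{v,a}$ joins $I$ and covers $v$. Discard the exceptional clients.

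Run the subroutine twice, in this order:

| | $K_a$ | $D$ | $m$ |
|---|---|---|---|
| First run | $J_a$ | $\tau kq$ | $\lceil qk^{1.1}\rceil$ |
| Second run | $J_a^-\setminus N[I]$ | $2q\sqrt k$ | $\lceil qk^{0.6}\rceil$ |

Since $q\le2k^5$, the respective values of $m^{0.99}$ are at least $qk^{1.039}/2$ and $qk^{0.544}/2$. These exceed the corresponding $D$ for $k\ge k_0$.

Call a vertex of $W$ a *survivor* if it is neither covered nor discarded. From now on, $K_a$ denotes the set used in the second run. A survivor $v$ was a client in neither run, so:

- **(d)** Fewer than $qk^{1.1}$ items have $J_a\cap B_2(v)\ne\emptyset$.
- **(e)** Fewer than $qk^{0.6}$ items have $K_a\cap B_2(v)\ne\emptyset$.

**Step 4: recluster.** Apply Lemma 8 to the survivors, with $m=q\sqrt k/2$, $P_v=\emptyset$, and
$$
T_v=\{a:J_a\cap B_2(v)\ne\emptyset\}.
$$
For light $v$, put $A_v=\emptyset$. For heavy $v$, put $A_v=\{a:J_a\cap N[v]\ne\emptyset\}$, which is large enough by (b). Discard the exceptional clients, and let $W'$ consist of the others.

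Every heavy $v\in W'$ chooses an item in $A_v\cap Y$. Vertices choosing the same item $a$ form a new cluster. It lies in $N[J_a]$ and hence has diameter at most $\rho+2$. Light vertices keep their old clusters.

Fix $v\in W'$. Every new cluster meeting $N[v]$ corresponds to an item of $T_v\cap Y$. By (d) and $m\le k^{5.5}$, the number of these clusters is at most
$$
m^{-0.99}qk^{1.1}=2m^{0.01}k^{0.6}\le2k^{0.655}.
$$

An old cluster still meeting $N[v]$ contains an uncovered light vertex $w\in N[v]$. Since $N[w]\cap N[I]=\emptyset$, property (c) supplies at least $q/4$ items of this cluster with $K_a\cap B_2(v)\ne\emptyset$. By (e), there are at most $4k^{0.6}$ such clusters. The total is at most $k^{0.7}$ for $k\ge k_0$.

All three applications of Lemma 8 have $k^5\le m\le k^{O(1)}$. The discarded fraction is therefore at most $k^{-1}+3k^{-5\eta}\le k^{-\eta}$. Steps 1 and 2 take $O(\rho\log k)$ rounds, and Steps 3 and 4 take $O(\rho\log k\log^*n)$ rounds. ∎

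### 4.3 Small cluster degree

**Lemma 10.** Let $W$ be a set of uncovered vertices with a $(k,\rho)$-clustering, where $k\ge2$. In $O(\rho\log^3k\,(\log^2k+\log^*n))$ rounds we can deterministically enlarge $I$ so that at most $|W|/(4k)$ vertices of $W$ remain uncovered.

*Proof.* A vertex of $W$ is *active* until it is covered or discarded. Let $\mathcal A_v$ be the set of clusters containing an active vertex of $N[v]$.

Process the powers of two $d=2^{\lceil\log k\rceil},\dots,2,1$, maintaining $|\mathcal A_v|\le d$ for every active $v$. The *clients* are the active vertices with $|\mathcal A_v|>d/2$. Below we show how to cover a $1/32$ fraction of the clients in $O(\rho\log k\,(\log^2k+\log^*n))$ rounds.

For fixed $d$, the client set only shrinks. After $O(\log k)$ repetitions it has size at most $|W|/(4k(\log k+2))$. Discard the remaining clients and halve $d$. No active vertex remains after $d=1$, so the lemma follows.

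To perform one repetition, let $Q$ be the client set. For $v\in Q$ and $C\in\mathcal A_v$, choose an active vertex $u(v,C)\in C\cap N[v]$. For cluster weights $z$, define
$$
\Lambda(z)=\sum_{v\in Q}\sum_{C\in\mathcal A_v}z_C,
\qquad
\Gamma(z)=\sum_{v\in Q}\sum_{C\in\mathcal A_v}\ \sum_{C'\in(\mathcal A_v\cup\mathcal A_{u(v,C)})\setminus\{C\}}z_Cz_{C'}.
$$
Start with $z_C=1/(8d)$. Then $\Gamma\le\Lambda/4$ and $\Lambda\ge|Q|/16$, so $\Lambda-2\Gamma\ge|Q|/32$.

Let $\sigma=\log(8d)$ and $\mu_j=2-j/\sigma$. In step $j=1,\dots,\sigma$, replace $z_C$ by $z'_C=2z_C\xi_C$. Choose $\xi$ by applying Lemma 7 to $\mu_j\Gamma(z')-\Lambda(z')$, with $p=1/2$ and $\varepsilon=1/(16\sigma)$. The quadratic coefficients sum to at most $8\Gamma(z)$, so
$$
\mu_j\Gamma(z')-\Lambda(z')\le\mu_j\Gamma(z)-\Lambda(z)+\Gamma(z)/\sigma=\mu_{j-1}\Gamma(z)-\Lambda(z).
$$
These steps take the claimed time. At the end, $z$ is Boolean and $\Lambda-\Gamma\ge|Q|/32$.

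Select the clusters with $z_C=1$. Call an active vertex $u$ *free* if its own cluster is the unique selected cluster in $\mathcal A_u$. Free vertices in different clusters are nonadjacent. Each selected cluster can therefore add an MIS of its free vertices to $I$.

A client $v$ with $i$ selected clusters in $\mathcal A_v$ contributes at most $i-i(i-1)\le1$ to $\Lambda-\Gamma$. Its contribution is positive only if some $u(v,C)$ is free, in which case $v$ is now covered. Thus at least $|Q|/32$ clients are covered. ∎

### 4.4 Proof of Theorem 2

Let $\gamma=\eta/2$ and $k^*=\max\{k_0,\log n\}^2$. We define a procedure $\mathrm{Solve}(W,k,\rho)$. It takes an uncovered set $W$ with a $(k,\rho)$-clustering and leaves at most $k^{-\gamma}|W|/4$ of its vertices uncovered.

If $k\le k^*$, use Lemma 10. Otherwise:

1. Apply Lemma 9 twice, with degree parameters $k$ and $k^{0.7}$. Both are at least $\max\{k_0,\log n\}$. Since $0.7^2<1/2$, this produces a set $W'$ with a $(\sqrt k,\rho+4)$-clustering.
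2. Call $\mathrm{Solve}(W',\sqrt k,\rho+4)$.
3. Make the same call on the vertices of $W'$ that are still uncovered, using the restricted clustering.

By induction, the uncovered fraction is at most
$$
k^{-\eta}+k^{-0.7\eta}+\left(\frac{k^{-\gamma/2}}4\right)^2\le\frac{k^{-\gamma}}4,
$$
provided $k_0$ is sufficiently large.

Consider $\mathrm{Solve}(W,n,1)$ with singleton clusters. At depth $i$ there are $2^i$ calls, each with $k=n^{2^{-i}}$. Thus the sum of $\log k$ over the calls at any one depth is $\log n$. The depth and all values of $\rho$ are $O(\log\log n)$.

The applications of Lemma 9 therefore take $O(\log n\,(\log\log n)^2\log^*n)$ rounds in total. At the leaves $\log k=O(\log\log n)$, so the applications of Lemma 10 take $O(\log n\,(\log\log n)^5)$ rounds in total.

Starting from $I=\emptyset$, run this procedure $\lceil1/\gamma\rceil$ times, each time on all uncovered vertices. At most $n(n^{-\gamma}/4)^{\lceil1/\gamma\rceil}<1$ vertices remain uncovered. Hence $I$ is a 2-ruling set. The schedule depends only on $n$, so no vertex needs to know any global count. ∎

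## 5. Proof of Theorem 1

Compute $I$ and $S$ by Theorem 3. Apply Fact B to $G[S]$, whose maximum degree is $O(\log^8n)$. In $O(\log\log n)$ rounds this gives an independent set $J\subseteq S$. With high probability, every component of $G[S\setminus N[J]]$ has at most $n'=\log^{O(1)}n$ vertices.

We may take $n'\ge\log^2n$, so that the original identifiers are at most $2^{n'}$. Apply Theorem 2 to all these components in parallel, with size bound $n'$. This takes
$$
O(\log n'\,(\log\log n')^5)=O(\log\log n\,(\log\log\log n)^5)
$$
rounds. Let $J'$ be the union of the outputs. Then $J\cup J'$ is a 2-ruling set of $G[S]$.

Since $S\cap N[I]=\emptyset$, the set $I\cup J\cup J'$ is independent. Every vertex is within distance 3 of $I$ or within distance 1 of $S$. In the latter case, it is within distance 3 of $J\cup J'$. Hence $I\cup J\cup J'$ is a 3-ruling set of $G$. ∎
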